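\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^n}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\Ht}{\widetilde{H}^s}
\newcommand{\G}{\mathsf{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Beurling's estimate for powers of the Laplacian]{Beurling's estimate for higher powers of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet problem for $(-\Delta)^s$ in open sets of $\R^n$ or of the torus $\T$, $n\geq2$, for any real $s>(n-1)/2$. We prove that if the complement of a bounded open set is connected, then the solutions are of class $C^{s-(n-1)/2}$ up to the boundary, with a constant that does not depend on the shape of the set. The exponent is attained outside a ray. This extends Beurling's estimate for harmonic functions in simply connected plane domains to every order and dimension in which a curve has positive capacity. In particular, polyharmonic functions in even dimensions gain half a derivative over the theorem of Mayboroda and Maz'ya. A pointwise bound for the Green function follows. The proof uses no maximum principle. It rests on the conformally covariant operator of order $2s$ of the sphere $\Sp$.
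\end{abstract}

\maketitle

\section{Introduction and statement of results}

For $0<s\leq1$ the regularity theory of $(-\Delta)^s$ is built on the maximum principle and on Harnack's inequalities. On the torus, L.~Roncal and P.~R.~Stinga \cite{RS} obtained the interior and boundary inequalities from the extension problem of Caffarelli and Silvestre \cite{CS}. They also generalized that problem to all noninteger $s>0$, and pointed out that their argument for Harnack's inequality breaks down when $s>1$. In that range the maximum principle itself fails, see \cite{AJS}. Boundary regularity is understood for every $s$ in smooth domains \cite{Grubb,ROS}. In this paper we ask what remains of it when the only information on the boundary is \textit{topological}.

The model is a theorem of A.~Beurling \cite{Beurling}, see also \cite[Chapter~III]{GM}. A harmonic function that vanishes on a piece of the boundary of a simply connected plane domain decays there at least like the square root of the distance. The slit plane shows that the exponent is the best possible. We prove the corresponding result for
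\begin{equation}\label{range}
n\geq2,\qquad s>\frac{n-1}{2},\qquad\hbox{with the exponent}\qquad\kappa:=s-\frac{n-1}{2}.
\end{equation}
These assumptions are in force throughout the paper. They cannot be relaxed, see Remark \ref{rem:range}.

Let $\Omega$ be an open set, $K$ its complement and $d(x)=\dist(x,K)$. We denote by $\Ht(\Omega)$ the closure of $C_c^\infty(\Omega)$ in $H^s(\R^n)$, or in $H^s(\T)$ if $\Omega\subset\T$. The Dirichlet problem is
\begin{equation}\label{D}
(-\Delta)^su=f\quad\hbox{in}~\Omega,\qquad u\in\Ht(\Omega).
\end{equation}
It has a unique solution when $\Omega\subset\R^n$ is bounded. Write $\kappa=l+\alpha$, with $l\geq0$ an integer and $0<\alpha\leq1$. We set $C^\kappa=C^{l,\alpha}$, and $[u]_\kappa$ is the $\alpha$-H\"older seminorm of $\nabla^lu$.

\begin{thm}[Beurling estimate]\label{thm:global}
Let $\Omega\subset\R^n$ be a bounded open set with connected complement, and let $f\in L^2(\Omega)$. Then the solution of \eqref{D} belongs to $C^\kappa(\R^n)$ and
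$$[u]_\kappa+\sup_{x\in\Omega}\frac{|u(x)|}{d(x)^\kappa}\leq C(\diam\Omega)^{s-1/2}\|f\|_{L^2(\Omega)},$$
where $C$ depends only on $n$ and $s$.
\end{thm}

For example, solutions of $\Delta^2u=f$ are of class $C^{0,1/2}$ in every bounded domain of $\R^4$ that is homeomorphic to a ball. In bounded simply connected plane domains the solutions are of class $C^{s-1/2}$, for every real $s>1/2$.

Theorem \ref{thm:global} follows from a local result. Given a ball $B$ and $f\in L^2(B)$, we say that $u$ is a \textit{solution in $B$} if $\int_{\R^n}|u|(1+|x|)^{-n-2s}\,dx<\infty$, if $\eta u\in\Ht(\Omega)$ for all $\eta\in C_c^\infty(B)$, and if
$$\int_{\R^n}u\,(-\Delta)^s\varphi\,dx=\int_Bf\varphi\,dx,\quad\hbox{for all}~\varphi\in C_c^\infty(\Omega\cap B).$$

\begin{thm}[Local estimate]\label{thm:local}
Let $\Omega=\R^n\setminus K$ be open. Suppose that every sphere of radius less than $1$ centered at a point of $K\cap B_1$ meets $K$. Let $u$ be a solution in $B_1$ and put
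$$\cN:=\|u\|_{L^2(B_1)}+\int_{\R^n}\frac{|u(x)|}{(1+|x|)^{n+2s}}\,dx+\|f\|_{L^2(B_1)}.$$
Then $\|u\|_{C^\kappa(B_{1/2})}\leq C\cN$ and $|u|\leq C\cN d^\kappa$ in $B_{1/2}$, where $C$ depends only on $n$ and $s$.
\end{thm}

On $\T$ the operator $(-\Delta)^s$ is the Fourier multiplier $|\nu|^{2s}$, $\nu\in\mathbb{Z}^n$, as in \cite{RS}.

\begin{thm}[Estimate on the torus]\label{thm:torus}
Let $\Omega=\T\setminus K$, where $K$ is a nonempty closed set whose connected components all have diameter at least $\delta\in(0,1]$. Then, for each $f\in L^2(\Omega)$, problem \eqref{D} has a unique solution, and $\|u\|_{C^\kappa(\T)}\leq C\|f\|_{L^2(\Omega)}$, with $C$ depending only on $n$, $s$ and $\delta$.
\end{thm}

\begin{thm}[Green function]\label{thm:green}
Let $\Omega$ be as in Theorem \ref{thm:global}. The Green function of \eqref{D} satisfies
$$|G(x,y)|\leq C\,\frac{d(x)^\kappa\,d(y)^\kappa}{|x-y|},\quad x,y\in\Omega,~x\neq y,$$
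where $C$ depends only on $n$ and $s$.
\end{thm}

\begin{thm}[Optimality]\label{thm:sharp}
Let $e$ be a unit vector and $\Sigma=\{te:t\geq0\}$.
\begin{enumerate}[$(1)$]
\item For $\Omega=\R^n\setminus\Sigma$ and $f=0$, the function $u^*(x)=(|x|-x\cdot e)^\kappa$ is a solution in every ball.
\item For $\Omega=B_1\setminus\Sigma$ there exists $f\in C_c^\infty(\R^n)$ such that the solution of \eqref{D} does not differ from any polynomial by $o(|x|^\kappa)$ at the origin. In particular it is not $o(d^\kappa)$, and it is not in $C^{\kappa+\varepsilon}(\R^n)$ for any $\varepsilon>0$.
\end{enumerate}
\end{thm}

Let us compare these statements with earlier work. The closest result is due to S.~Mayboroda and V.~Maz'ya \cite{MM}, and concerns integers $s=m$, dimensions $n\leq2m+1$ and arbitrary bounded domains. For odd $n$ they proved that the derivatives of order $m-(n-1)/2$ are bounded. So in that case the exponent $\kappa$ is theirs, and connectedness is not needed. For even $n$ they proved that the derivatives of order $m-n/2$ are bounded. These derivatives can be discontinuous, see \cite{MM2} and \cite[Section~3.2]{BM}. By Theorem \ref{thm:global} they are H\"older continuous of exponent $1/2$ as soon as the complement is connected. For the biharmonic equation in the plane, sharp H\"older exponents were found by Kondrat'ev, Kop\'a\v{c}ek, Lekveishvili and Oleinik \cite{KKLO}. The exponent $m-(n-1)/2$ for the exterior of a straight ray appears in \cite[Section~10.4]{KMR}. When $s<1$ symmetrization is available, see \cite{Betsakos}. For noninteger $s>1$, Eilertsen \cite{Eilertsen} studied Wiener regularity in the range $n/2-1\leq s<n/2$. We know of no earlier estimate with the sharp exponent under a connectedness assumption, either for noninteger $s>1$ or for integer $s$ in even dimensions $n\geq4$. In high dimensions polyharmonic solutions may even be unbounded \cite{Li}.

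Our method belongs to Maz'ya's theory of weighted positivity \cite{Mazya}. From \cite{MM} we take the idea of testing the equation first with $u/|x|$ and then with a second weight that singles out one scale. There the form $\int u\,(-\Delta)^su\,|x|^{-1}dx$ is shown to be nonnegative for integer $s$ and odd $n$. However, it takes negative values whenever $\kappa$ is not an integer, as formula \eqref{P0} below shows. The new point is to split it into two parts. The first part controls the radial derivative of $|x|^{-\kappa}u$ and is always nonnegative. The second is an integral, over all spheres centered at the origin, of the energy of the conformally covariant operator of order $2s$. That energy is indefinite, but it is nonnegative on functions that vanish near \textit{one point}, as stereographic projection from that point shows. This fact is familiar in the study of reverse Sobolev inequalities \cite{FKT,Hang}. Connectedness provides such a point on every sphere, and it does not matter how the point moves with the radius.

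Section \ref{sec:symbol} contains the analysis of $(-\Delta)^s$ in logarithmic polar coordinates. The weighted inequality is derived in Section \ref{sec:weight}. Theorems \ref{thm:global}, \ref{thm:local} and \ref{thm:torus} are proved in Section \ref{sec:holder}, Theorem \ref{thm:green} in Section \ref{sec:green}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}. We abbreviate $A=(-\Delta)^s$, and solutions are taken to be real valued. Unless otherwise indicated, $c$ and $C$ are positive constants that depend only on $n$ and $s$.

\section{The fractional Laplacian on the cylinder}\label{sec:symbol}

Let $Y$ be a spherical harmonic of degree $k$ and $r=|x|$. For $-n<\Rea\zeta<2s$ we have, in $\R^n\setminus\{0\}$,
\begin{equation}\label{mellin}
A(r^\zeta Y)=4^s\,\frac{\Gamma(\frac{k+n+\zeta}{2})\,\Gamma(\frac{k+2s-\zeta}{2})}{\Gamma(\frac{k+n+\zeta-2s}{2})\,\Gamma(\frac{k-\zeta}{2})}\,r^{\zeta-2s}Y.
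\end{equation}
This formula is well known, compare \cite{Yafaev}. Indeed, the Fourier transform of $r^\zeta Y$ is $c_ni^{-k}2^\zeta\Gamma(\frac{k+n+\zeta}{2})\Gamma(\frac{k-\zeta}{2})^{-1}|\xi|^{-\zeta-n}Y$, in the sense of meromorphic families of distributions, see \cite[Chapter~IV]{SW}. Using this for $\zeta$ and for $\zeta-2s$ gives \eqref{mellin} when $-n<\Rea\zeta<0$. The remaining values follow by analytic continuation, because $A\varphi=O(|x|^{-n-2s})$ for a test function $\varphi$.

We use \eqref{mellin} on the line $\zeta=\kappa+i\tau$, $\tau\in\R$. Put
$$p=k+\tfrac{n-1}{2}+s,\qquad q=k+\tfrac{n-1}{2}-s,\qquad\gamma_y(\tau)=\frac{2^{y-1}}{\sqrt\pi}\,\Gamma\Big(\frac{y+1+i\tau}{2}\Big)\Gamma\Big(\frac{y-i\tau}{2}\Big).$$
By \eqref{range} we have $p-q=2s>1$ and $p+q\geq1$. The multiplier in \eqref{mellin} becomes
$$P_k(\tau)=\gamma_p(\tau)/\gamma_q(\tau).$$
The duplication formula gives $\gamma_y(0)=\Gamma(y)$, so that
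\begin{equation}\label{P0}
P_k(0)=\frac{\Gamma(k+\frac{n-1}{2}+s)}{\Gamma(k+\frac{n-1}{2}-s)}.
\end{equation}
Let $\mathcal{B}$ be the operator on $\Sp$ that multiplies the spherical harmonics of degree $k$ by $P_k(0)$. It is the conformally covariant operator of order $2s$, see \cite{Beckner,Branson}.

\begin{lem}\label{lem:conformal}
Suppose that $V\in C^\infty(\Sp)$ vanishes in a neighborhood of a point $e$. Then
$$\int_{\Sp}V\,\mathcal{B}V\,d\theta\geq0\qquad\hbox{and}\qquad\int_{\Sp}(1-\theta\cdot e)^\kappa\,\mathcal{B}V\,d\theta=0.$$
\end{lem}

\begin{proof}
Let $\mathcal{S}:\R^{n-1}\to\Sp\setminus\{e\}$ be the inverse stereographic projection. Its conformal factor is $J(w)=2/(1+|w|^2)=1-\mathcal{S}(w)\cdot e$. The function $v=J^{\frac{n-1}{2}-s}\,V\circ\mathcal{S}$ is in $C_c^\infty(\R^{n-1})$, and
\begin{equation}\label{covariance}
(\mathcal{B}V)\circ\mathcal{S}=J^{-\frac{n-1}{2}-s}(-\Delta_{\R^{n-1}})^sv.
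\end{equation}
We recall why. For $-\frac{n-1}{2}<s<0$, the Funk--Hecke formula shows that $\mathcal{B}$ has kernel $c|\theta-\theta'|^{1-n-2s}$, with the same constant as the Riesz kernel of $(-\Delta_{\R^{n-1}})^s$. In that case \eqref{covariance} follows from $|\mathcal{S}(w)-\mathcal{S}(w')|^2=J(w)J(w')|w-w'|^2$. Both sides of \eqref{covariance} are holomorphic in $\Rea s>-\frac{n-1}{2}$, so the identity persists.

Since $d\theta=J^{n-1}dw$, the two integrals in the statement equal $\int v\,(-\Delta)^sv\,dw\geq0$ and $\int(-\Delta)^sv\,dw=0$, respectively.
\end{proof}

Next we show that the real part of $P_k$ is smallest at $\tau=0$. It is essential that this holds for \textit{every} $k$, whatever the sign of $P_k(0)$. We write $\langle k\rangle=1+k$ and $\langle k,\tau\rangle=(\langle k\rangle^2+\tau^2)^{1/2}$.

\begin{lem}\label{lem:symbol}
For all $k\geq0$ and $\tau\in\R$ the following hold.
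\begin{enumerate}[(i)]
\item $\Rea P_k(\tau)\geq P_k(0)+c\tau^2\langle k,\tau\rangle^{2s-2}$.
\item $P_k(\tau)=P_k(0)-ib_k\tau+\tau^2Q_k(\tau)$, where $b_k\geq c\langle k\rangle^{2s-2}$ and $|Q_k(\tau)|\leq C\langle k,\tau\rangle^{2s-2}$.
\item $P_k(0)\geq1-C\langle k\rangle^{2s-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Item \textit{(iii)} is clear, because $P_k(0)\sim k^{2s}$ as $k\to\infty$. As $P_k(-\tau)=\overline{P_k(\tau)}$, we take $\tau>0$. For $y>0$, Euler's product for the Gamma function gives
$$\frac{\gamma_y(\tau)}{\Gamma(y)}=\prod_{j\geq0}\Big(1-\frac{i\tau}{y+2j}\Big)^{-1}\Big(1+\frac{i\tau}{y+2j+1}\Big)^{-1}=e^{-\lambda(y)+i\phi(y)},$$
where, with $\vartheta(y)=\arctan(\tau/y)$,
$$\lambda(y)=\frac12\sum_{j\geq0}\log\Big(1+\frac{\tau^2}{(y+j)^2}\Big),\qquad\phi(y)=\sum_{j\geq0}(-1)^j\vartheta(y+j).$$
We differentiate in $y$. The first series is then compared with an integral, and the second is alternating with decreasing terms. This yields
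\begin{equation}\label{derivatives}
\frac12\log\Big(1+\frac{\tau^2}{y^2}\Big)\leq-\lambda'(y)\leq\frac12\log\Big(1+\frac{\tau^2}{(y-1)^2}\Big),\qquad0<-\phi'(y)\leq\frac{\tau}{y^2+\tau^2},
\end{equation}
where the upper bound for $-\lambda'$ requires $y>1$. Since $\phi$ is positive and decreasing, and $\phi(y)+\phi(y+1)=\vartheta(y)$,
\begin{equation}\label{phase}
\tfrac12\vartheta(y)\leq\phi(y)\leq\vartheta(y)\quad\hbox{for}~y>0,\qquad\phi(y)\leq\tfrac\pi4\quad\hbox{for}~y\geq1.
\end{equation}
When $q>0$ we have $P_k(0)>0$ and
$$P_k(\tau)=P_k(0)e^{L-i\Theta},\qquad L=\lambda(q)-\lambda(p),\quad\Theta=\phi(q)-\phi(p).$$
In this case $b_k=P_k(0)\beta_k$, with $\beta_k=\partial_\tau\Theta|_{\tau=0}=\int_q^p\sum_j(-1)^j(y+j)^{-2}\,dy$. The last integrand lies between $\frac12y^{-2}$ and $y^{-2}$, by the argument used for \eqref{phase}.

\textit{Step 1. Large $k$.} Here $p$ and $q-1$ are comparable to $k$. Thus $\beta_k\approx k^{-2}$ and $b_k\approx k^{2s-2}$. By \eqref{derivatives},
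$$\Big(1+\frac{\tau^2}{p^2}\Big)^s\leq e^L\leq\Big(1+\frac{\tau^2}{(q-1)^2}\Big)^s,\qquad0<\Theta\leq\frac{2s\tau}{q^2+\tau^2}.$$
Set $X=k^{-2s}\tau^2\langle k,\tau\rangle^{2s-2}$. Then $e^L-1\approx X$ and $e^L\Theta^2\leq Ck^{-2}X$. Hence $e^L\cos\Theta-1\geq cX$ for large $k$, which is \textit{(i)}. Moreover,
$$|e^{L-i\Theta}-1+i\beta_k\tau|\leq(e^L-1)+\tfrac12\Theta^2+|\Theta-\beta_k\tau|.$$
The last term is at most $C\tau^3k^{-3}$ if $\tau\leq1$, by the series for $\phi'$, and at most $C\tau k^{-2}$ if $\tau\geq1$. In both cases it is bounded by $CX$, because $s>1/2$. This gives \textit{(ii)}.

Finitely many values of $k$ remain. For each of them $P_k$ is smooth and, by Stirling's formula, $P_k(\tau)\sim\tau^{2s}$ as $\tau\to\infty$. The bound for $Q_k$ follows. It is therefore enough to show that $b_k>0$ and that $\tau^{-2}(\Rea P_k(\tau)-P_k(0))$ has a positive lower bound on bounded intervals.

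\textit{Step 2. The case $q>0$.} We have already seen that $b_k>0$. Notice that $e^{\lambda(q)-\lambda(q+1)}=1/\cos\vartheta(q)$, and that $0<\Theta<\vartheta(q)<\pi/2$ by \eqref{phase}. As $p>q+1$, we get from \eqref{derivatives}
$$e^L\cos\Theta\geq e^{\lambda(q+1)-\lambda(p)}\geq\big(1+\tau^2/p^2\big)^{s-1/2}.$$

\textit{Step 3. The case $q\leq0$.} Let $q'=1-q$, so that $p\geq q'\geq1$. The reflection formula gives $\gamma_q\gamma_{q'}=\pi/(\sin\pi q-i\sinh\pi\tau)$. Therefore
$$P_k(\tau)=Z\,e^{-\Lambda+i\Phi}(\sin\pi q-i\sinh\pi\tau),$$
where $Z=\Gamma(p)\Gamma(q')/\pi$, $\Lambda=\lambda(p)+\lambda(q')$ and $\Phi=\phi(p)+\phi(q')$. Put $S=1/p+1/q'\leq2$. For $y\geq1$ we have $\frac{\tau}{y(1+\tau^2)}\leq\vartheta(y)\leq\frac{\tau}{y}$. Together with \eqref{phase} and $\sin\Phi\geq2\Phi/\pi$, this shows that
\begin{equation}\label{Phi}
0<\Phi\leq\min\{\tau S,\pi/2\},\qquad(1+\tau^2)\sin\Phi\geq\tau S/\pi.
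\end{equation}
In particular $b_k=Z(\pi-\sin(\pi q)\,\partial_\tau\Phi|_{\tau=0})\geq Z(\pi-2)>0$. Next,
$$I:=\frac{\Rea P_k(\tau)-P_k(0)}{Z}=e^{-\Lambda}\sinh(\pi\tau)\sin\Phi-\sin(\pi q)\big(1-e^{-\Lambda}\cos\Phi\big).$$
The product formula for $\sinh$ says that $\sinh\pi\tau=\pi\tau e^{2\lambda(1)}=\pi\tau(1+\tau^2)e^{2\lambda(2)}$.

If $\sin\pi q\leq0$, then $I\geq\pi\tau\sin\Phi\geq\tau^2S/(1+\tau^2)$.

If $\sin\pi q>0$, then $q<-1$, and so $p\geq q'>2$ and $S<1$. Since $\sum_j(y+j)^{-2}\leq(y-\frac12)^{-1}\leq\frac{4}{3y}$ for $y\geq2$, we have $\Lambda\leq\frac23\tau^2S$. Also, $1-\cos\Phi=\tan(\Phi/2)\sin\Phi\leq\Phi\sin\Phi\leq\tau\sin\Phi$. Consequently, by \eqref{Phi},
\begin{align*}
I&\geq\pi\tau(1+\tau^2)\sin\Phi-\Lambda-(1-\cos\Phi)\\
&\geq(\pi-1)\tau(1+\tau^2)\sin\Phi-\frac23\tau^2S\geq\Big(\frac13-\frac1\pi\Big)\tau^2S.
\end{align*}
The last constant is positive, and the lemma is proved.
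\end{proof}

\section{A weighted inequality}\label{sec:weight}

In this section $\Omega=\R^n\setminus K$, and we assume that
\begin{equation}\label{spheres}
\hbox{$K$ is closed and meets every sphere centered at the origin.}
\end{equation}
In particular $0\in K$.

\begin{prop}\label{prop:weight}
There is a constant $C_0=C_0(n,s)>0$ such that, for all $u\in C_c^\infty(\Omega)$ and all $\rho>0$,
\begin{equation}\label{weighted}
\rho^{-2s-1}\int_{B_\rho}u^2\,dx\leq C\int_{\R^n}(Au)\,u\,w_\rho\,dx,\qquad w_\rho(x):=\frac{C_0}{|x|}+\frac{1}{|x|+\rho}.
\end{equation}
\end{prop}

\begin{proof}
Define $V\in C_c^\infty(\R\times\Sp)$ by $u(e^t\theta)=e^{\kappa t}V(t,\theta)$. Let $V_k$ be its component of degree $k$ in spherical harmonics and $\widehat{V}_k$ the Fourier transform of $V_k$ in $t$. We use the norms
$$\|V\|_\mu^2=\sum_{k\geq0}\int_\R\langle k,\tau\rangle^{2\mu}\|\widehat{V}_k(\tau)\|_{L^2(\Sp)}^2\,\frac{d\tau}{2\pi},\quad\mu\in\R,$$
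and $(\cdot,\cdot)$ is the scalar product of $L^2(\R\times\Sp)$. Let $\mathcal{P}$ and $\mathcal{Q}$ be the operators with multipliers $P_k(\tau)$ and $Q_k(\tau)$. Fourier inversion and \eqref{mellin} give $Au=r^{\kappa-2s}\mathcal{P}V$ away from the origin. Since $2\kappa+n=2s+1$, for any smooth function $h$ of one variable we have
\begin{equation}\label{transfer}
\int_{\R^n}(Au)\,u\,\frac{h(\log|x|)}{|x|}\,dx=(\mathcal{P}V,hV).
\end{equation}

By \eqref{spheres}, for each $t$ the function $V(t,\cdot)$ vanishes near some point of the sphere. Lemma \ref{lem:conformal} then says that
$$a(t):=\sum_{k\geq0}P_k(0)\|V_k(t)\|_{L^2(\Sp)}^2\geq0.$$
This is the only place where the geometry enters. By Lemma \ref{lem:symbol}\textit{(i)},
\begin{equation}\label{first}
(\mathcal{P}V,V)\geq\int_\R a\,dt+c\|V_t\|_{s-1}^2.
\end{equation}

Now let $g(t)=e^t/(e^t+\rho)$. Then $0<g<1$, $g'=g(1-g)$ and $g''=(1-2g)g'$. All derivatives of $g$ are bounded uniformly in $\rho$. Hence multiplication by $g$ is bounded for each norm $\|\cdot\|_\mu$, uniformly in $\rho$. (For integers $\mu\geq0$ this is Leibniz's rule; the general case follows by duality and interpolation.) Set
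$$\mathcal{F}=\sum_{k\geq0}\langle k\rangle^{2s-2}\int_\R g'\,\|V_k(t)\|_{L^2(\Sp)}^2\,dt.$$
For each $\varepsilon>0$ we have $\langle k,\tau\rangle^{2s-2}\leq\varepsilon^2\tau^2\langle k,\tau\rangle^{2s-2}+C_\varepsilon\langle k\rangle^{2s-2}$. As $(g')^2\leq g'$ and $(g'V)_t=g'V_t+(1-2g)g'V$, it follows that
$$\|g'V\|_{s-1}\leq C\varepsilon\big(\|V_t\|_{s-1}+\|g'V\|_{s-1}\big)+C_\varepsilon\mathcal{F}^{1/2}.$$
Taking $\varepsilon$ small, we obtain
\begin{equation}\label{cutoff}
\|g'V\|_{s-1}\leq C\big(\|V_t\|_{s-1}+\mathcal{F}^{1/2}\big).
\end{equation}
By Lemma \ref{lem:symbol}\textit{(ii)}, integration by parts in $t$, and \eqref{cutoff},
\begin{align*}
(\mathcal{P}V,gV)&=\int_\R g\,a\,dt+\frac12\sum_{k\geq0}b_k\int_\R g'\,\|V_k(t)\|_{L^2(\Sp)}^2\,dt+(\mathcal{Q}V_t,\,gV_t+g'V)\\
&\geq c\mathcal{F}-C\|V_t\|_{s-1}\big(\|V_t\|_{s-1}+\mathcal{F}^{1/2}\big)\geq\frac c2\,\mathcal{F}-C\|V_t\|_{s-1}^2.
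\end{align*}
We add a large multiple $C_0$ of \eqref{first} and get
$$(\mathcal{P}V,(C_0+g)V)\geq c\Big(\int_\R a\,dt+\mathcal{F}\Big).$$
By \eqref{transfer}, the left hand side is $\int(Au)\,u\,w_\rho\,dx$. Finally, Lemma \ref{lem:symbol}\textit{(iii)} and $0\leq g'a\leq a$ give
$$\int_\R a\,dt+C\mathcal{F}\geq(g'V,V)=\int_{\R^n}\frac{\rho}{(|x|+\rho)^2}\,\frac{u^2}{|x|^{2s}}\,dx\geq\frac{\rho^{-2s-1}}{4}\int_{B_\rho}u^2\,dx.\qedhere$$
\end{proof}

For bounded $\Omega$ and $F\in H^{-s}(\R^n)$, let $\G F\in\Ht(\Omega)$ be the solution of $Au=F$ in $\Omega$. The operator $\G$ is symmetric. Put $D_j=\{2^{j-1}\leq|x|<2^j\}$, $j\in\mathbb{Z}$, and
$$M(u)=\sup_{\rho>0}\rho^{-s-1/2}\|u\|_{L^2(B_\rho)}.$$
Since $s+\frac12=\frac n2+\kappa$, the finiteness of $M(u)$ means that $u=O(|x|^\kappa)$ in quadratic mean.

\begin{prop}\label{prop:decay}
Let $\Omega$ be bounded and assume \eqref{spheres}.
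\begin{enumerate}[(i)]
\item If $f\in L^2(\R^n)$, then $M(\G f)\leq C\sum_{j\in\mathbb{Z}}2^{j(s-1/2)}\|f\|_{L^2(D_j)}$.
\item If $\Omega\subset B_1$ and $F\in H^{-s}(\R^n)$ vanishes in $B_\varepsilon$, then $M(\G F)\leq C_\varepsilon\|F\|_{H^{-s}}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F$ be the datum in either case. Let $u_i$ be the solution in $\Omega_i=\{d>1/i\}$. It is the projection of $\G F$ onto $\Ht(\Omega_i)$ for the scalar product $\langle Au,v\rangle$. Thus $u_i\to\G F$ in $H^s$, and it suffices to estimate $M(u_i)$. This quantity is finite, because $u_i$ vanishes near the origin. The weight $w_\rho$ is smooth in a neighborhood of $\overline{\Omega_i}$. Hence $u_iw_\rho\in\Ht(\Omega_i)$, and \eqref{weighted} extends to $u_i$ by density. Therefore
$$M(u_i)^2\leq C\sup_{\rho>0}\langle F,u_iw_\rho\rangle.$$
In case \textit{(i)} we use $w_\rho\leq C/|x|$ to get
$$\int_{D_j}|fu_i|\,w_\rho\,dx\leq C2^{j(s-1/2)}\|f\|_{L^2(D_j)}M(u_i).$$
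We sum in $j$ and divide by $M(u_i)$. In case \textit{(ii)}, the derivatives of $w_\rho$ are bounded outside $B_{\varepsilon/2}$ uniformly in $\rho$. So $\langle F,u_iw_\rho\rangle\leq C_\varepsilon\|F\|_{H^{-s}}\|u_i\|_{H^s}\leq C_\varepsilon\|F\|_{H^{-s}}^2$.
\end{proof}

\section{H\"older estimates up to the boundary}\label{sec:holder}

We first localize the equation. Away from the support of a function $v$, the distribution $Av$ is the smooth function
$$Tv(x)=c_{n,s}\int_{\R^n}\frac{v(y)}{|x-y|^{n+2s}}\,dy,$$
where the real constant $c_{n,s}$ is zero if $s$ is an integer. Let $u$ be a solution in $B_1$. Let $\eta,\tilde\eta\in C_c^\infty(B_1)$, with $\tilde\eta=1$ near $\supp\eta$. Then
\begin{equation}\label{localize}
A(\eta u)=\eta\big(f-T((1-\tilde\eta)u)\big)+[A,\eta](\tilde\eta u)\quad\hbox{in}~\Omega.
\end{equation}
If $K\cap B_1=\emptyset$ this holds in all of $\R^n$. As $2s>1$, we have $\big||\xi|^{2s}-|\xi'|^{2s}\big|\leq C(1+|\xi-\xi'|)^{2s}(1+|\xi'|)^{2s-1}$. The inequalities of Peetre and Young then give, for some $N=N(n,s)$,
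\begin{equation}\label{commutator}
\|[A,\eta]v\|_{H^{\mu-2s}}\leq C\|\eta\|_{C^N}\|v\|_{H^{\mu-1}},\quad0\leq\mu\leq2s.
\end{equation}
The next lemma is standard and needs no connectedness.

\begin{lem}\label{lem:standard}
Let $u$ be a solution in $B_1$ and let $\cN$ be as in Theorem \ref{thm:local}.
\begin{enumerate}[(i)]
\item There is $\eta_0\in C_c^\infty(B_1)$, equal to $1$ in $B_{7/8}$, such that $\|\eta_0u\|_{H^s}\leq C\cN$.
\item If $K\cap B_1=\emptyset$, then $\|u\|_{C^\kappa(B_{1/2})}\leq C\cN$.
\end{enumerate}
\end{lem}

\begin{proof}
For \textit{(i)}, choose $\eta_j\in C_c^\infty(B_{15/16})$, $j\geq0$, with $0\leq\eta_j\leq1$ and $\|\eta_j\|_{C^N}\leq C2^{jN}$, where we may assume $N\geq s$. We require that $\eta_0=1$ in $B_{7/8}$ and that $\eta_{j+1}=1$ within distance $c2^{-j}$ of $\supp\eta_j$. Let $a_j=\|\eta_ju\|_{H^s}$. Testing \eqref{localize} with $\eta_ju\in\Ht(\Omega)$ and using \eqref{commutator}, we find
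$$a_j\leq C^{j+1}\big(\cN+\|\eta_{j+1}u\|_{H^{s-1}}\big).$$
We have $\|v\|_{H^{s-1}}\leq\varepsilon\|v\|_{H^s}+\varepsilon^{-s}\|v\|_{L^2}$ for $0<\varepsilon<1$. Hence there is $b=b(n,s)\geq2^N$ such that, for each $\omega\in(0,1)$,
$$a_j\leq\omega a_{j+1}+C_\omega b^j\cN.$$
Moreover $a_j=O(b^j)$, because $u\in H^s_{\mathrm{loc}}(B_1)$. Take $\omega=1/(2b)$ and iterate to get $a_0\leq C\cN$.

In case \textit{(ii)}, \eqref{localize} and \eqref{commutator} give $\|\eta u\|_{H^\mu}\leq C_{\eta,\tilde\eta}(\cN+\|\tilde\eta u\|_{H^{\mu-1}})$ for $0\leq\mu\leq2s$. After finitely many steps we reach $\mu=2s$. We conclude by Sobolev's embedding, since $2s-n/2=\kappa+s-1/2>\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Fix $z\in K\cap B_{3/4}$. We claim that
\begin{equation}\label{growth}
\|u\|_{L^2(B_\rho(z))}\leq C\cN\rho^{n/2+\kappa},\quad0<\rho\leq1/4.
\end{equation}
The complement of $\Omega'=\Omega\cap B_{1/8}(z)$ meets every sphere centered at $z$. Take $\eta\in C_c^\infty(B_{1/8}(z))$ equal to $1$ in $B_{1/16}(z)$, and $\chi\in C_c^\infty(B_{1/32}(z))$ equal to $1$ in $B_{1/64}(z)$. Then $v=\eta u\in\Ht(\Omega')$, and $\|v\|_{H^s}\leq C\cN$ by Lemma \ref{lem:standard}\textit{(i)}. If $\G$ is the solution operator of $\Omega'$, then
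\begin{equation}\label{split}
v=\G f_1+\G F,\qquad f_1=\chi\big(f-T((1-\eta)u)\big),\quad F=(1-\chi)Av.
\end{equation}
Here $\|f_1\|_{L^2}+\|F\|_{H^{-s}}\leq C\cN$, and $F$ vanishes in $B_{1/64}(z)$. We apply both parts of Proposition \ref{prop:decay} with center $z$. The series in part \textit{(i)} is bounded by $C\|f_1\|_{L^2}$, because $s>1/2$. This proves \eqref{growth} for $\rho\leq1/16$. For the other radii it is obvious.

Now let $x\in B_{1/2}\cap\Omega$ and $\delta=\delta(x)=\min\{d(x),1/8\}$. The function $\tilde u(y)=\delta^{-\kappa}u(x+\delta y)$ solves $A\tilde u=\tilde f$ in the whole unit ball, with $\|\tilde f\|_{L^2(B_1)}\leq\delta^{s-1/2}\cN$. We also have
\begin{equation}\label{rescaled}
\|\tilde u\|_{L^2(B_1)}+\int_{\R^n}\frac{|\tilde u(y)|}{(1+|y|)^{n+2s}}\,dy\leq C\cN.
\end{equation}
This is immediate if $\delta=1/8$. Otherwise we use \eqref{growth} at a point of $K$ nearest to $x$. It gives $\|\tilde u\|_{L^2(B_R)}\leq C\cN R^{n/2+\kappa}$ for $1\leq R\leq1/(8\delta)$. The part of the integral in \eqref{rescaled} where $|y|>1/(8\delta)$ is at most $C\delta^{2s-\kappa}\cN$. Since $\kappa<2s$, a dyadic summation yields \eqref{rescaled}.

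By Lemma \ref{lem:standard}\textit{(ii)} applied to $\tilde u$,
\begin{equation}\label{pointwise}
|\nabla^iu(x)|\leq C\cN\delta(x)^{\kappa-i},\quad0\leq i\leq l,\qquad[\nabla^lu]_{C^{0,\alpha}(B_{\delta(x)/2}(x))}\leq C\cN.
\end{equation}
As $u=0$ almost everywhere on $K\cap B_1$, we may set $u=0$ and $\delta=0$ there. The first estimate in \eqref{pointwise} shows that $u\in C^l(B_{1/2})$, and that its derivatives up to order $l$ vanish on $K$. It remains to see that $|\nabla^lu(x)-\nabla^lu(x')|\leq C\cN|x-x'|^\alpha$. This follows from the second estimate in \eqref{pointwise} if $|x-x'|<\frac12\max\{\delta(x),\delta(x')\}$, and from the first one otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
The set $K$ is connected and unbounded, so it meets every sphere centered at one of its points. The inequality to be proved is invariant under translations and dilations. Thus we may assume that $0\in\Omega$ and $\diam\Omega=1/4$. The energy estimate gives $\cN\leq C\|f\|_{L^2(\Omega)}$, and Theorem \ref{thm:local} applies.
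\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Let $u$ solve \eqref{D}. We extend $u$, $f$ and $K$ periodically to $\R^n$. For $\varphi\in C_c^\infty(\R^n)$, a comparison of Fourier coefficients shows that the periodization of $A\varphi$ is $(-\Delta_{\T})^s$ applied to the periodization of $\varphi$; compare \cite{RS2}. Hence $u$ is a solution in every ball of radius $\delta/2$. By the hypothesis on the components, $K$ meets each sphere of radius less than $\delta/2$ centered at one of its points. From now on the constants may depend on $\delta$. Theorem \ref{thm:local}, rescaled, gives
$$\|u\|_{C^\kappa(\T)}+\sup_\Omega\frac{|u|}{d^\kappa}\leq C\big(\|u\|_{L^2}+\|f\|_{L^2}\big).$$
Let $\bar u$ be the mean of $u$. Then $\|u-\bar u\|_{L^2}^2\leq\langle Au,u\rangle\leq\|f\|_{L^2}\|u\|_{L^2}$. Averaging over a small ball of radius $\rho$ centered on $K$, we get
$$|\bar u|\leq C\rho^\kappa\big(\|u\|_{L^2}+\|f\|_{L^2}\big)+C\rho^{-n/2}\|u-\bar u\|_{L^2}.$$
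For $\rho$ small enough these two inequalities imply $\|u\|_{L^2}\leq C\|f\|_{L^2}$. This proves the estimate, and with it uniqueness. The case $f=0$ shows that $1\notin\Ht(\Omega)$. Thus $\langle Au,u\rangle$ is coercive on this closed subspace, and a solution exists.
\end{proof}

\begin{rem}
Theorem \ref{thm:local} also contains a Phragm\'en--Lindel\"of principle. Let $K$ be connected and unbounded. Suppose that $u$ is a solution with $f=0$ in every ball and that $u=o(|x|^\kappa)$ at infinity. Applying the theorem to $u(R\,\cdot)$ and letting $R\to\infty$, we find $u\equiv0$. By Theorem \ref{thm:sharp}(1), the growth condition cannot be weakened to $O(|x|^\kappa)$.
\end{rem}

\section{Pointwise bound for the Green function}\label{sec:green}

Let $\eta\in C_c^\infty(B_{1/2})$ be radial and equal to $1$ near the origin. Let $E_0$ be the inverse Fourier transform of $(1-\eta(\xi))|\xi|^{-2s}$. Away from the origin $E_0$ is smooth and rapidly decreasing, together with its derivatives. Also $|E_0(x)|\leq C/|x|$, because $2s>n-1$. The function $E=\eta E_0$ therefore satisfies
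$$AE=\delta_0-h,\qquad h\in C^\infty(\R^n),\quad|h(x)|\leq C(1+|x|)^{-n-2s}.$$
For $y\in\Omega$ put $\varrho=d(y)$ and $h_y(x)=\varrho^{-n}h((x-y)/\varrho)$. The Green function, that is, the kernel of $\G$, is then
\begin{equation}\label{green}
G(x,y)=\varrho^{2s-n}E\Big(\frac{x-y}{\varrho}\Big)+\G h_y(x).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:green}]
The first term in \eqref{green} vanishes unless $|x-y|<\varrho/2$, and in that case $d(x)\geq\varrho/2$. It obeys the desired bound because $2s-n=2\kappa-1$.

Let $u=\G h_y$. We place the origin at a point of $K$ nearest to $y$. Then \eqref{spheres} holds and $|h_y(x)|\leq C\varrho^{2s}(\varrho+|x|)^{-n-2s}$. Let $\varphi\in L^2$ be supported in $D_i$. By the symmetry of $\G$ and Proposition \ref{prop:decay}\textit{(i)},
\begin{align*}
\Big|\int u\varphi\,dx\Big|=\Big|\int h_y\,\G\varphi\,dx\Big|&\leq M(\G\varphi)\sum_{j\in\mathbb{Z}}2^{j(s+1/2)}\|h_y\|_{L^2(D_j)}\\
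&\leq C2^{i(s-1/2)}\|\varphi\|_{L^2}\sum_{j\in\mathbb{Z}}\frac{2^{j(n+\kappa)}\varrho^{2s}}{(\varrho+2^j)^{n+2s}}\leq C2^{i(s-1/2)}\varrho^\kappa\|\varphi\|_{L^2}.
\end{align*}
Since $s-\frac12=\frac n2+\kappa-1$ is positive, we can sum in $i$ and obtain
\begin{equation}\label{dual}
\|u\|_{L^2(B_\rho)}\leq C\varrho^\kappa\rho^{n/2+\kappa-1},\quad\rho>0.
\end{equation}
Fix $x\in\Omega$ and let $R=\max\{|x-y|,\varrho\}$, so that $|x|\leq2R$. In $B_{R/2}(x)$ we have $R^{2s}|h_y|\leq C\varrho^{2s}R^{-n}\leq C\varrho^\kappa R^{\kappa-1}$. Together with \eqref{dual}, this shows that the function $w\mapsto u(x+Rw/2)$ satisfies the hypotheses of Theorem \ref{thm:local}, with $\cN\leq C\varrho^\kappa R^{\kappa-1}$. Evaluating at $w=0$, we conclude that
$$|u(x)|\leq C\varrho^\kappa R^{\kappa-1}\Big(\frac{d(x)}{R}\Big)^\kappa\leq C\,\frac{d(x)^\kappa d(y)^\kappa}{|x-y|}.\qedhere$$
\end{proof}

\section{The complement of a ray}\label{sec:sharp}

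\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Write $u^*=r^\kappa V^*$, with $V^*(\theta)=(1-\theta\cdot e)^\kappa$. Let $\varphi\in C_c^\infty(\R^n\setminus\Sigma)$. We expand $V^*$ in spherical harmonics and use \eqref{mellin} with $\zeta=\kappa$. By Lemma \ref{lem:conformal},
$$\int_{\R^n}u^*A\varphi\,dx=\int_0^\infty r^{\kappa-2s+n-1}\int_{\Sp}V^*\,\mathcal{B}[\varphi(r\,\cdot)]\,d\theta\,dr=0.$$
To check the boundary condition, split $V^*=2^{-\kappa}|\theta-e|^{2\kappa}$ into smooth pieces supported where $|\theta-e|\approx2^{-i}$, $i\geq0$. By scaling, their norms in $H^s(\Sp)$ are at most $C2^{-i(2\kappa+\frac{n-1}{2}-s)}=C2^{-i\kappa}$. Next we cut dyadically in $r$. The piece of $u^*$ with $r\approx2^{-j}$ and $|\theta-e|\approx2^{-i}$ is in $C_c^\infty(\R^n\setminus\Sigma)$. For $j$ bounded below, its $H^s(\R^n)$ norm is $O(2^{-j/2}2^{-i\kappa})$, since $\kappa+n/2-s=1/2$. These norms are summable. Hence $\eta u^*\in\Ht(\R^n\setminus\Sigma)$ for each $\eta\in C_c^\infty(\R^n)$, which proves (1).

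For (2), let $\G$ be the solution operator of $B_1\setminus\Sigma$. As in \eqref{split} with $z=0$, we write $v=\eta u^*=\G f_1+\G F$. Now $f_1\in C_c^\infty(\R^n)$, and $F\in H^{-s}$ vanishes in $B_{1/64}$. The function $u^*$ vanishes on $\Sigma$ but not on the whole line containing $\Sigma$, so it is not a polynomial in $B_1$. Let $2\varepsilon>0$ be its distance in $L^2(B_1)$ to the space $\Pi$ of polynomials of degree at most $\kappa$. We approximate $F$ in $H^{-s}$ by some $f_2\in C_c^\infty(\R^n)$ that vanishes in $B_{1/128}$. By Proposition \ref{prop:decay}\textit{(ii)}, this can be done so that $u=\G(f_1+f_2)$ satisfies $M(u-v)\leq\varepsilon$. By homogeneity,
$$\|\rho^{-\kappa}u(\rho\,\cdot)-u^*\|_{L^2(B_1)}\leq\varepsilon,\quad0<\rho\leq1/16.$$
Thus $\rho^{-\kappa}u(\rho\,\cdot)$ stays at distance at least $\varepsilon$ from $\Pi$. If $u$ were a polynomial plus $o(|x|^\kappa)$, that distance would tend to zero as $\rho\to0$.
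\end{proof}

\begin{rem}\label{rem:range}
If $s\leq(n-1)/2$, then a segment has zero $H^s$-capacity, see \cite[Chapter~5]{AH}. In that case $\Ht(B_1\setminus\Sigma)=\Ht(B_1)$, and solutions need not decay at the slit. So \eqref{range} is the exact range in which connectedness of the complement forces decay at the boundary.
\end{rem}

\begin{rem}
The condition on spheres in Theorem \ref{thm:local} cannot be dropped in general. For instance, let $n/2<s<(n+1)/2$ and $K=\{0\}$. Then $|x|^{2s-n}$ is a solution in $B_1$ with $f=0$, and its exponent $2s-n=2\kappa-1$ is smaller than $\kappa$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AJS} N. Abatangelo, S. Jarohs and A. Salda\~na,
{On the loss of maximum principles for higher-order fractional Laplacians},
\textit{Proc. Amer. Math. Soc.} \textbf{146} (2018), 4823--4835.

\bibitem{AH} D. R. Adams and L. I. Hedberg,
\textit{Function Spaces and Potential Theory},
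Springer, Berlin, 1996.

\bibitem{BM} A. Barton and S. Mayboroda,
{Higher-order elliptic equations in non-smooth domains: history and recent results},
arXiv:1508.04993.

\bibitem{Beckner} W. Beckner,
{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality},
\textit{Ann. of Math. (2)} \textbf{138} (1993), 213--242.

\bibitem{Betsakos} D. Betsakos,
{Symmetrization, symmetric stable processes, and Riesz capacities},
\textit{Trans. Amer. Math. Soc.} \textbf{356} (2004), 735--755.

\bibitem{Beurling} A. Beurling,
\textit{\'Etudes sur un probl\`eme de majoration},
Thesis, Uppsala, 1933.

\bibitem{Branson} T. P. Branson,
{Sharp inequalities, the functional determinant, and the complementary series},
\textit{Trans. Amer. Math. Soc.} \textbf{347} (1995), 3671--3742.

\bibitem{CS} L. Caffarelli and L. Silvestre,
{An extension problem related to the fractional Laplacian},
\textit{Comm. Partial Differential Equations} \textbf{32} (2007), 1245--1260.

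\bibitem{Eilertsen} S. Eilertsen,
{On weighted positivity and the Wiener regularity of a boundary point for the fractional Laplacian},
\textit{Ark. Mat.} \textbf{38} (2000), 53--75.

\bibitem{FKT} R. L. Frank, T. K\"onig and H. Tang,
{Reverse conformally invariant Sobolev inequalities on the sphere},
\textit{J. Funct. Anal.} \textbf{282} (2022), 109339.

\bibitem{GM} J. B. Garnett and D. E. Marshall,
\textit{Harmonic Measure},
Cambridge Univ. Press, Cambridge, 2005.

\bibitem{Grubb} G. Grubb,
{Fractional Laplacians on domains, a development of H\"ormander's theory of $\mu$-transmission pseudodifferential operators},
\textit{Adv. Math.} \textbf{268} (2015), 478--528.

\bibitem{Hang} F. Hang,
{On the higher order conformal covariant operators on the sphere},
\textit{Commun. Contemp. Math.} \textbf{9} (2007), 279--299.

\bibitem{KKLO} V. A. Kondrat'ev, J. Kop\'a\v{c}ek, D. M. Lekveishvili and O. A. Oleinik,
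{Sharp estimates in H\"older spaces and the exact Saint-Venant principle for solutions of the biharmonic equation},
\textit{Trudy Mat. Inst. Steklov.} \textbf{166} (1984), 91--106.

\bibitem{KMR} V. A. Kozlov, V. G. Maz'ya and J. Rossmann,
\textit{Spectral Problems Associated with Corner Singularities of Solutions to Elliptic Equations},
Amer. Math. Soc., Providence, 2001.

\bibitem{Li} H. Li,
{Counterexamples for polyharmonic Dirichlet problems and $m$-harmonic capacity},
arXiv:2611.39554.

\bibitem{MM} S. Mayboroda and V. Maz'ya,
{Regularity of solutions to the polyharmonic equation in general domains},
\textit{Invent. Math.} \textbf{196} (2014), 1--68.

\bibitem{MM2} S. Mayboroda and V. Maz'ya,
{Polyharmonic capacity and Wiener test of higher order},
\textit{Invent. Math.} \textbf{211} (2018), 779--853.

\bibitem{Mazya} V. Maz'ya,
{The Wiener test for higher order elliptic equations},
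\textit{Duke Math. J.} \textbf{115} (2002), 479--512.

\bibitem{RS} L. Roncal and P. R. Stinga,
{Fractional Laplacian on the torus},
\textit{Commun. Contemp. Math.} \textbf{18} (2016), 1550033.

\bibitem{RS2} L. Roncal and P. R. Stinga,
{Transference of fractional Laplacian regularity},
in: \textit{Special Functions, Partial Differential Equations and Harmonic Analysis},
Springer Proc. Math. Stat. \textbf{108} (2014), 203--212.

\bibitem{ROS} X. Ros-Oton and J. Serra,
{The Dirichlet problem for the fractional Laplacian: regularity up to the boundary},
\textit{J. Math. Pures Appl.} \textbf{101} (2014), 275--302.

\bibitem{SW} E. M. Stein and G. Weiss,
\textit{Introduction to Fourier Analysis on Euclidean Spaces},
Princeton Univ. Press, Princeton, 1971.

\bibitem{Yafaev} D. Yafaev,
{Sharp constants in the Hardy--Rellich inequalities},
\textit{J. Funct. Anal.} \textbf{168} (1999), 121--144.

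\end{thebibliography}
\end{document}
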